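# Knots are determined by their complements in L-spaces, and virtually in hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the oriented knot complement conjecture for every Heegaard Floer L-space and for every closed 3-manifold with RFRS fundamental group. In particular, every closed hyperbolic 3-manifold has a finite cover in which all knots are determined by their complements. We also extend the Boyer–Lines obstruction to cosmetic surgery beyond homology spheres. For any 3-manifold with torus boundary, a purely cosmetic pair of slopes forces the rational longitude to be null-homologous and the two Dedekind sums to agree.

## 1. Introduction

Throughout, $M$ is a compact, connected, oriented 3-manifold whose boundary is a torus. We write $M(\gamma)$ for the Dehn filling along a slope $\gamma$, and $K_\gamma$ for the core of the filling torus. The symbol $\cong$ means orientation-preserving homeomorphism. Distinct slopes $\alpha,\beta$ form a *cosmetic pair* if $M(\alpha)\cong M(\beta)$.

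Watson [Wat] used Khovanov homology to obstruct lens space and finite fillings, and related thin branch sets to L-space fillings. Behind such obstructions lies the problem of deciding which slopes can produce a given manifold. The basic conjecture says that at most one can.

**Conjecture** ([Go], [Ki, Problem 1.81]). *If $\partial M$ is incompressible, then $M$ has no cosmetic pair.*

A knot $K$ in a closed oriented 3-manifold $Y$ is *determined by its complement* if every knot in $Y$ with the same oriented exterior is the image of $K$ under an orientation-preserving homeomorphism of $Y$. This holds whenever no nontrivial surgery on $K$ gives $Y$. So the conjecture implies the *oriented knot complement conjecture*: knots whose exteriors have incompressible boundary are determined by their complements. Both the incompressibility and the orientations are needed [BHW].

### Previous results

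The knot complement conjecture was known in the following cases.

* It holds in $S^3$, by Gordon–Luecke [GL], and in circle bundles over surfaces of genus at least two, by Cremaschi–Yarmola [CY].
* It holds for null-homologous knots in L-spaces, by Gainullin [Gai]. See [LM, It] for applications and partial extensions.
* It holds for null-homotopic knots. For $b_1>0$ this follows from Gabai and Lackenby [Ga, La]. For the recent general case, see the references in [Lee, §1.2].
* S.-J. Lee [Lee] recently proved it for manifolds with finite fundamental group, and for knots in rational homology spheres whose homology class is nonzero and has self-linking zero. He deduced the cosmetic crossing conjecture for knots whose branched double cover is an L-space.

Lee's correction-term argument treats slopes at distance one from the rational longitude. For finite fundamental groups he handles the other slopes using the cyclic and finite filling theorems. No such distance bounds hold for L-space fillings.

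### New results

**Theorem A.** *Suppose that $\partial M$ is incompressible and that at least two slopes on $\partial M$ give L-spaces. Then $M$ has no cosmetic pair.*

*In particular, let $K$ be a knot in an L-space $Y$ whose exterior has incompressible boundary. Then no nontrivial surgery on $K$ gives $Y$, and $K$ is determined by its complement.*

The knots excluded here are the unknot and the cores of Heegaard solid tori in lens space summands.

Following Agol [Ag1], a group $\Gamma$ is *RFRS* if it has a chain $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ of finite-index normal subgroups with trivial intersection, such that each map $\Gamma_i\to\Gamma_i/\Gamma_{i+1}$ factors through a torsion-free abelian group. Subgroups of RFRS groups are RFRS.

**Theorem B.** *Let $K$ be a knot in a closed oriented 3-manifold $Y$, and suppose that a nontrivial surgery on $K$ gives a manifold $\cong Y$. Then $K$ is killed by every homomorphism from $\pi_1(Y)$ to an RFRS group. If $\pi_1(Y)$ is itself RFRS, then $K$ bounds an embedded disc.*

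*Consequently, if $\pi_1(Y)$ is RFRS, then every knot in $Y$ is determined by its complement.*

By work of Agol, Wise and Przytycki–Wise, a closed irreducible 3-manifold that is not a graph manifold has a finite cover with RFRS fundamental group [Ag1, Ag2, PW]. This gives the following.

**Corollary 1.1.** *Every closed hyperbolic 3-manifold has a finite cover $Y$ such that, in $Y$ and in all finite covers of $Y$, every knot is determined by its complement. The same holds for every closed oriented irreducible 3-manifold that is not a graph manifold.*

Theorem A follows from a result that needs no hypothesis on $M$. Here $s(q,p)$ is the Dedekind sum.

**Theorem C.** *Suppose that $M$ has a cosmetic pair. Then:*

1. *The rational longitude is zero in $H_1(M;\mathbb Z)$. Thus $M$ is the exterior of a null-homologous knot in a closed 3-manifold.*
2. *The two slopes are $p/q$ and $p/q'$ for the same $p>0$, and $s(q,p)=s(q',p)$.*
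3. *If $b_1(M)=1$, the symmetrized Alexander polynomial satisfies $\Delta_M''(1)=0$.*

*In particular, a knot $K$ in any closed oriented 3-manifold is determined by its complement unless $[K]$ is torsion and has the same order as its self-linking number in $\mathbb Q/\mathbb Z$.*

For $H_1(M)\cong\mathbb Z$, parts 2 and 3 are due to Boyer and Lines [BL]. For $p=1$ and $b_1(M)=1$, part 1 is due to Lee.

In Watson's setting we obtain the following. Let $\tau(r)$, for $r\in\mathbb Q\cup\{\infty\}$, denote the rational closures of a four-ended tangle.

**Corollary 1.2.** *Suppose that the branched double cover of the tangle has incompressible boundary. If $\tau(r)$ is Khovanov thin, then it is not isotopic to any other $\tau(r')$. If two closures are thin, then all closures are pairwise non-isotopic.*

We do not prove the full conjecture.

### Methods

Two fillings in a cosmetic pair are joined by a cobordism with $n$ two-handles and signature $-n$. For Theorem B we glue its ends together and apply multiplicativity of the signature along Agol's tower of covers.

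For Theorem C we follow Boyer and Lines in comparing Casson–Gordon and Casson–Walker invariants. Wu and Ni–Wu [Wu, NW] combined that comparison with Floer homology. Two difficulties appear when $H_1(M)$ has torsion. The characters of the two fillings are different characters of $M$, and the signature formula acquires error terms. We find a canonical group of characters common to both fillings, and remove the error by an integrality argument. We then average correction terms, as Lee does, using a weighting that works for all slopes and reproduces Dedekind reciprocity.

## 2. Results used

Homology has integer coefficients unless stated otherwise.

**Dedekind sums** [RG]. For coprime $q$ and $p>0$,
$$s(q,p)=\sum_{r=1}^{p-1}\frac rp\left(\frac{qr}p-\Big\lfloor\frac{qr}p\Big\rfloor-\frac12\right).\tag{2.1}$$
This depends only on $q$ modulo $p$, is odd in $q$, and is unchanged when $q$ is inverted modulo $p$. For coprime $a,a'>0$,
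$$s(a,a')+s(a',a)=-\frac14+\frac{a^2+a'^2+1}{12aa'}.\tag{2.2}$$

**(F1) Rho invariants** [APS]. A closed oriented 3-manifold $Y$ with a character $\chi\colon H_1(Y)\to U(1)$ has an invariant $\rho(Y,\chi)\in\mathbb R$. If $Z$ is a compact oriented 4-manifold with a character $\chi$, then
$$\rho(\partial Z,\chi)=\sigma(Z)-\sigma_\chi(Z),$$
where $\sigma_\chi$ is the twisted signature. For lens spaces, $\sum_\chi\rho(L(p,q),\chi)=\pm4p\,s(q,p)$, with a sign that depends only on orientation conventions.

**(F2) Correction terms** [OS, BG]. A closed oriented 3-manifold $Y$ with a torsion spin$^c$ structure $\mathfrak t$ has an invariant $d(Y,\mathfrak t)\in\mathbb Q$. It is the Ozsváth–Szabó correction term if $b_1(Y)=0$, and the fully twisted correction term of Behrens–Golla in general.

Let $W$ be a negative semidefinite cobordism from $Y$ to $Y'$ such that both inclusions are isomorphisms on $H_1(\,\cdot\,;\mathbb Q)$. If a spin$^c$ structure $\mathfrak s$ on $W$ is torsion on both ends, then
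$$d(Y',\mathfrak s|_{Y'})-d(Y,\mathfrak s|_Y)\ge\frac{c_1(\mathfrak s)^2+b_2^-(W)}4 .$$

**(F3) The Casson–Walker invariant** [Wal]. Let $K$ be a null-homologous knot in a rational homology sphere $Y$, with exterior $M$. Normalize the Alexander polynomial so that $\Delta_M(t)=\Delta_M(t^{-1})$ and $\Delta_M(1)=1$. In Walker's normalization,
$$\operatorname{CW}(Y_{p/q}(K))=\operatorname{CW}(Y)-s(q,p)+\frac qp\,\Delta_M''(1).$$

**(F4) Floer simple manifolds** [RR, Propositions 1.3, 1.4, 2.2 and Corollary 2.3]. Suppose that $M$ has two L-space slopes. Write $H_1(M)=\mathbb Z\oplus T$ with $T$ finite, and let $\phi$ be the projection to $\mathbb Z$. Normalize the Turaev torsion as $\sum_{\phi(h)\ge0}a_h[h]$ with $a_0\ne0$. Then every $a_h$ is $0$ or $1$, and $a_h=1$ when $\phi(h)$ is large.

The polynomial $(1-t)\sum_h a_ht^{\phi(h)}$ equals $\Delta_M$ up to a scalar and a power of $t$, by the usual relation between torsion and the Alexander polynomial. If $\partial M$ is incompressible, its degree is one more than the Thurston norm of a generator of $H_2(M,\partial M)$. In particular, the degree is at least one.

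L-spaces may be taken with coefficients in $\mathbb Z$ or in $\mathbb F_2$. The results of [RR] are stated over $\mathbb Z$ and also hold over $\mathbb F_2$, as used in [HRRW]. Corollary 1.2 uses $\mathbb F_2$.

**(F5) Null-homotopic cores** ([Ga, Theorem 1.8], [La, Theorem A.21]; compare its use in [Ni]). If $M$ is irreducible and $H_2(M)\neq0$, then $K_\gamma$ is null-homotopic in $M(\gamma)$ for at most one slope $\gamma$.

## 3. A definite cobordism between the fillings

The kernel of $H_1(\partial M)\to H_1(M)$ is infinite cyclic. Write its generator as $k\lambda$, with $\lambda$ primitive and $k\ge1$. The slope $\lambda$ is the *rational longitude*. Complete it to a basis $\mu,\lambda$ of $H_1(\partial M)$. Every other slope is uniquely $a\mu+b\lambda$ with $a>0$ and $\gcd(a,b)=1$.

The following lemma is essentially [Wat, Lemma 3.2].

**Lemma 3.1.** *Let $\gamma=a\mu+b\lambda$ with $a>0$.*

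1. *We have $b_1(M(\gamma))=b_1(M)-1$, whereas $b_1(M(\lambda))=b_1(M)$.*
2. *The torsion subgroup of $H_1(M(\gamma))$ has order $c_Ma$, where $c_M>0$ depends only on $M$.*
3. *In $H_1(M(\gamma))$, the class $[K_\gamma]$ generates the image of $H_1(\partial M)$ and has order $ak$. Moreover $\lambda=\pm a[K_\gamma]$.*

*Proof.* We have $H_1(M(\gamma))=H_1(M)/\langle\gamma\rangle$. The class $\gamma$ has infinite order and $\lambda$ has finite order, which gives part 1.

If $\mu$ has divisibility $e$ in $H_1(M)/\text{torsion}$, then $\gamma$ has divisibility $ae$. So the torsion of the quotient has order $ae\,|\operatorname{Tor}H_1(M)|$, which gives part 2.

The group $H_1(\partial M)/\langle\gamma\rangle$ is infinite cyclic and generated by the core, and $\lambda$ is $\pm a$ times this generator. Its image in $H_1(M(\gamma))$ is its quotient by $k\lambda$. This gives part 3. ∎

By parts 1 and 2, any cosmetic pair can be written as
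$$\alpha=p\mu+q\lambda,\qquad \beta=p\mu+q'\lambda,\qquad p>0,\quad q<q'.\tag{3.1}$$

Let $\gamma=a\mu+b\lambda$ and $\gamma'=a'\mu+b'\lambda$, where $a,a'>0$ and $ab'-a'b=1$. Then $\gamma'$ is a framing of $K_\gamma$. Attaching a 2-handle with this framing gives a cobordism $W(\gamma,\gamma')$ from $M(\gamma)$ to $M(\gamma')$.

Since $a\gamma'=a'\gamma+\lambda$, the curve $\gamma'$ is rationally homologous in $M$ to $(a'/a)\gamma$. The rational self-linking of the framed knot is therefore $\pm a'/a$. Its sign is determined by $\gamma\cdot\gamma'=\mu\cdot\lambda$, and so is the same for all such pairs. We fix the orientation of $\lambda$ once and for all so that this sign is negative. Then $W(\gamma,\gamma')$ is negative semidefinite, with signature $-1$.

The same computation shows that
$$\text{the self-linking number of }[K_\gamma]\text{ has order }a\text{ in }\mathbb Q/\mathbb Z.\tag{3.2}$$

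Given (3.1), list in increasing order the reduced fractions in $[q/p,\,q'/p]$ with denominator at most $p$. Call them $b_0/a_0,\dots,b_n/a_n$. Consecutive Farey fractions satisfy $a_ib_{i+1}-a_{i+1}b_i=1$. So the slopes $\gamma_i=a_i\mu+b_i\lambda$ form a path
$$\alpha=\gamma_0,\ \gamma_1,\ \dots,\ \gamma_n=\beta.\tag{3.3}$$
Stacking the cobordisms $W(\gamma_i,\gamma_{i+1})$ and using Novikov additivity gives the following.

**Lemma 3.2.** *There is a cobordism $W$ from $M(\alpha)$ to $M(\beta)$ that consists of $n$ two-handles and has signature $-n$. Both $K_\alpha$ and $K_\beta$ are null-homotopic in $W$.*

The last assertion holds because $K_\alpha$ is the first attaching circle and $K_\beta$ is the last belt circle.

## 4. Finite covers: proof of Theorem B

For a finitely generated group $G$, let $G^{\rm fab}=H_1(G)/\text{torsion}$. Define
$$G_{(0)}=G,\qquad G_{(j+1)}=\ker\Big(G_{(j)}\to G_{(j)}^{\rm fab}\otimes\mathbb Z/(j+1)!\Big),\qquad R(G)=\bigcap_jG_{(j)}.$$
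Each $G_{(j)}$ is a characteristic subgroup of finite index.

**Lemma 4.1.** *Every homomorphism $\varphi$ from $G$ to an RFRS group $\Gamma$ kills $R(G)$.*

*Proof.* Let $(\Gamma_i)$ be a chain as in the definition. Suppose that $\varphi(G_{(j)})\subset\Gamma_i$ for all large $j$. For these $j$, the map $G_{(j)}\to\Gamma_i/\Gamma_{i+1}$ factors through a torsion-free abelian group, hence through $G_{(j)}^{\rm fab}$. It therefore kills $G_{(j+1)}$ once $|\Gamma_i/\Gamma_{i+1}|$ divides $(j+1)!$. By induction on $i$, we get $\varphi(R(G))\subset\bigcap_i\Gamma_i=1$. ∎

**Proposition 4.2.** *Let $W$ be a cobordism from $Y$ to $Y'$ that consists of $n$ two-handles and has signature $-n$. If $Y\cong Y'$, then the kernel of $\pi_1(Y)\to\pi_1(W)$ lies in $R(\pi_1(Y))$, and likewise for $Y'$.*

*Proof.* Put $G=\pi_1(Y)$, $G'=\pi_1(Y')$ and $Q=\pi_1(W)$. The maps $i\colon G\to Q$ and $i'\colon G'\to Q$ are onto. It suffices to prove that
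$$G_{(j)}=i^{-1}(Q_{(j)})\quad\text{and}\quad G'_{(j)}=i'^{-1}(Q_{(j)})\tag{4.1}$$
for all $j$. This is clear for $j=0$. Assume it for $j$.

Let $W_j\to W$ be the cover corresponding to $Q_{(j)}$, and let $N$ be its degree. By (4.1), its ends $Y_j$ and $Y'_j$ are the connected covers corresponding to $G_{(j)}$ and $G'_{(j)}$.

Choose an orientation-preserving diffeomorphism $f\colon Y\to Y'$. It carries $G_{(j)}$ to $G'_{(j)}$, so it lifts to a diffeomorphism $f_j\colon Y_j\to Y_j'$. Glue the ends of $W$ by $f$ to obtain a closed oriented 4-manifold $X$. Glue the ends of $W_j$ by $f_j$ to obtain an $N$-fold cover $X_j$ of $X$. Novikov additivity and multiplicativity of the signature of closed manifolds give
$$\sigma(W_j)=\sigma(X_j)=N\sigma(X)=N\sigma(W)=-Nn.$$

The cobordism $W_j$ consists of $Nn$ two-handles, so $H_2(W_j,Y_j;\mathbb Q)\cong\mathbb Q^{Nn}$. The intersection form of $W_j$ factors through the image of
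$$H_2(W_j;\mathbb Q)\to H_2(W_j,Y_j;\mathbb Q).$$
The form has rank at least $Nn$, so this map is onto. By the exact sequence of the pair, $H_1(Y_j;\mathbb Q)\to H_1(W_j;\mathbb Q)$ is injective.

Hence the surjection $G_{(j)}\to Q_{(j)}$ induces an isomorphism $G_{(j)}^{\rm fab}\to Q_{(j)}^{\rm fab}$. It follows that $G_{(j+1)}=i^{-1}(Q_{(j+1)})$. The same argument applies at the other end, and this proves (4.1) for $j+1$. ∎

*Proof of Theorem B.* Let $M$ be the exterior of $K$. The meridian and the surgery slope form a cosmetic pair $\{\alpha,\beta\}$. By Lemma 3.2 and Proposition 4.2, we have $K_\gamma\in R(\pi_1M(\gamma))$ for $\gamma=\alpha,\beta$. Lemma 4.1 gives the first assertion.

Now suppose that $\pi_1(Y)$ is RFRS. Then both cores are null-homotopic. Write $M=M_0\#Y_0$, where $Y_0$ is closed and $M_0$ is irreducible. Uniqueness of oriented prime decompositions gives $M_0(\alpha)\cong M_0(\beta)$. The group $\pi_1M_0(\gamma)$ is a free factor of $\pi_1M(\gamma)$. So for $\gamma=\alpha,\beta$ it is RFRS, and the core is null-homotopic in $M_0(\gamma)$.

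If $b_1(M_0(\alpha))>0$, then $b_1(M_0)\ge2$ by Lemma 3.1. Since $\chi(M_0)=0$, this gives $H_2(M_0)\ne0$, contradicting (F5). Thus $b_1(M_0(\alpha))=0$.

An RFRS group with finite abelianization is trivial. By the Poincaré conjecture, $M_0(\alpha)$ and $M_0(\beta)$ are both $S^3$. By [GL], $M_0$ is the exterior of the unknot. Hence $K$ bounds a disc.

Finally, suppose that two knots in $Y$ have the same oriented exterior. If the homeomorphism matches their meridians, it extends over $Y$. If it does not, both knots bound discs, and so they are equivalent. ∎

## 5. The Dedekind sums agree

In this section $\alpha,\beta$ is a cosmetic pair as in (3.1). We show that $2p\,(s(q,p)-s(q',p))$ has absolute value less than one, and then that it is an integer.

### 5.1. Common characters

Put $H=H_1(M)$ and $H_\gamma=H_1(M(\gamma))=H/\langle\gamma\rangle$.

**Lemma 5.1.** *There is an integer $m\geq1$ such that $H_\alpha/mH_\alpha$ and $H_\beta/mH_\beta$ are the same quotient of $H$, namely*
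$$\bar H=H/(\langle\lambda,p\mu\rangle+mH),$$
*and such that $\mu$ has order exactly $p$ in $\bar H$.*

*Proof.* Let $\ell$ be a prime dividing $p$. For $\gamma\in\{\alpha,\beta\}$, put $x_\gamma=(p/\ell)[K_\gamma]\in H_\gamma$. By Lemma 3.1, $\ell x_\gamma=\pm\lambda$ and $x_\gamma$ has order $k\ell$. In a finitely generated abelian group, an element of order divisible by $\ell$ is not divisible by every power of $\ell$.

So there is a least $h=h(\ell)\ge1$ such that $x_\gamma\notin\ell^hH_\gamma$ for at least one $\gamma\in\{\alpha,\beta\}$. By minimality, $x_\gamma\in\ell^{h-1}H_\gamma$ for both slopes. Hence $\lambda\in\ell^hH_\gamma$ for both slopes.

Let $m=\prod_{\ell\mid p}\ell^{h(\ell)}$. Then $\lambda\in mH_\gamma$ for both slopes, so $H_\gamma/mH_\gamma=\bar H$. The image of $H_1(\partial M)$ in $\bar H$ is cyclic, and each of $\mu$, $[K_\alpha]$ and $[K_\beta]$ generates it. It is killed by $p$. By the choice of $h(\ell)$, it is not killed by $p/\ell$ for any prime $\ell\mid p$. ∎

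### 5.2. A signature estimate

**Lemma 5.2.** $\ \big|2p\,(s(q,p)-s(q',p))\big|<1$.

*Proof.* Let $\Xi=\operatorname{Hom}(\bar H,U(1))$. For either filling, $\Xi$ is the set of all characters of order dividing $m$. Any homeomorphism preserves this set. Therefore
$$\sum_{\chi\in\Xi}\rho(M(\alpha),\chi)=\sum_{\chi\in\Xi}\rho(M(\beta),\chi).\tag{5.1}$$
Every $\chi\in\Xi$ kills $\lambda$. By Lemma 5.1, each $p$-th root of unity occurs as $\chi(\mu)$ for exactly $N=|\Xi|/p$ characters.

Form the 4-manifold
$$Z(M)=\big(M(\alpha)\times[0,1]\big)\ \cup_{M\times\{1\}}\ \big(M(\beta)\times[1,2]\big).$$
Its boundary is $-M(\alpha)\sqcup M(\beta)\sqcup L$, where $L$ is the union of the two filling solid tori $V_\alpha$ and $V_\beta$. It deformation retracts to $M\cup V_\alpha\cup V_\beta$. So every $\chi\in\Xi$ extends over it.

For comparison, let $V$ be a solid torus. Identify $\partial V$ with $\partial M$, preserving orientation, so that $\lambda$ is the meridian of $V$. Form $Z(V)$ in the same way. Its third boundary component is the same oriented manifold $L$. The root of unity $\omega=\chi(\mu)$ defines a character of $Z(V)$. This character agrees with $\chi$ on $L$, because $H_1(\partial M)\to H_1(L)$ is onto.

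By Wall's non-additivity theorem [W2], $\sigma(Z(M))$ depends only on the three lines in $H_1(\partial M;\mathbb R)$ killed in $V_\alpha$, $M$ and $V_\beta$. These are spanned by $\alpha$, $\lambda$ and $\beta$. Hence $\sigma(Z(M))=\sigma(Z(V))$.

Apply (F1) to both 4-manifolds and subtract:
$$\rho(M(\beta),\chi)-\rho(M(\alpha),\chi)=\rho(V(\beta),\omega)-\rho(V(\alpha),\omega)+e(\chi),\tag{5.2}$$
where $e(\chi)=\sigma_\omega(Z(V))-\sigma_\chi(Z(M))$.

By excision,
$$H_2(Z(M),M(\alpha);\mathbb C_\chi)\cong H_2(V_\beta,\partial V_\beta;\mathbb C_\chi).$$
If $\omega\ne1$, then $\chi$ is nontrivial on $V_\beta$ and this group vanishes. If $\omega=1$, it has dimension one. Its dimension bounds the rank of the twisted intersection form of $Z(M)$. The same statements hold for $Z(V)$. Thus:

* $e(\chi)=0$ if $\omega\neq1$;
* $|e(\chi)|\le2$ if $\omega=1$;
* $e(\chi)=0$ for the trivial character, since the ordinary signatures agree.

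So $\big|\sum_{\chi\in\Xi} e(\chi)\big|\le2(N-1)$. Now sum (5.2) over $\Xi$. Using (5.1) and the lens space formula in (F1), we obtain
$$4pN\,|s(q,p)-s(q',p)|\le2(N-1).$$
The lemma follows. ∎

### 5.3. Integrality

**Lemma 5.3.** *If $3\mid p$, then $q\equiv q'\pmod3$.*

*Proof.* Present $M(\mu)$ as integral surgery on a link in $S^3$, with $K_\mu$ in the link complement. After handle slides, the linking matrix is $B\oplus0$ with $B$ nonsingular (possibly empty). Since $[K_\mu]$ is torsion, its vector of linking numbers has the form $(v,0)$.

The slope $\lambda$ is a framing of $K_\mu$ and is rationally null-homologous in $M$. Its coefficient is therefore $c=v^TB^{-1}v$, and $c$ is an integer. So $M(\alpha)$ is obtained by adding $K_\mu$ to the link with coefficient $c+\varepsilon p/q$. The sign $\varepsilon=\pm1$ is the same for $M(\beta)$.

Both $q$ and $q'$ are units in the ring $\mathbb Z_3$ of 3-adic integers. Consider the symmetric matrix over $\mathbb Z_3$
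$$A_q=\begin{pmatrix}B&v\\ v^T&c+\varepsilon p/q\end{pmatrix},\qquad \det A_q=\varepsilon\,\frac pq\,\det B .$$
It presents the 3-primary part of the torsion linking form of $M(\alpha)$. To see this, replace the rational coefficient by an integer framing and a chain of integrally framed unknots. The block belonging to the added unknots has determinant $\pm q$, so it is invertible over $\mathbb Z_3$. Splitting it off orthogonally leaves $A_q\oplus0$. In the same way, $A_{q'}$ presents the 3-primary linking form of $M(\beta)$.

A nonsingular symmetric matrix over $\mathbb Z_3$ is congruent to a sum $\bigoplus_{j\ge0}3^jU_j$ with each $U_j$ invertible. Each $U_j$ is determined up to congruence by its rank and its determinant modulo 3. For $j=0$, these data are determined by the reduction of the matrix modulo 3. For $j\ge1$, they are invariants of the linking form presented by the matrix, by the classification of linking forms at odd primes [W1].

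Since $3\mid p$, we have $A_q\equiv A_{q'}\pmod 3$. Since $M(\alpha)\cong M(\beta)$, the two linking forms are isomorphic. So $A_q$ and $A_{q'}$ are congruent over $\mathbb Z_3$. The ratio $q'/q$ of their determinants is then the square of a unit, and hence is $1$ modulo 3. ∎

**Proposition 5.4.** $\ s(q,p)=s(q',p)$.

*Proof.* By (2.1),
$$2p\,s(q,p)=\frac{q(p-1)(2p-1)}3-2\sum_{r=1}^{p-1}r\Big\lfloor\frac{qr}p\Big\rfloor-\frac{p(p-1)}2 .$$
Therefore
$$2p\,(s(q,p)-s(q',p))\equiv\frac{(q-q')(p-1)(2p-1)}3\pmod{\mathbb Z}.$$
If $3\nmid p$, then 3 divides $(p-1)(2p-1)$. If $3\mid p$, then 3 divides $q-q'$ by Lemma 5.3. In both cases the left side is an integer. By Lemma 5.2 it is zero. ∎

## 6. The longitude is null-homologous

For a slope $\gamma\neq\lambda$, let $\bar d(\gamma)$ be the average of $d(M(\gamma),\mathfrak t)$ over the finitely many torsion spin$^c$ structures $\mathfrak t$. The next inequality holds for every $M$.

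**Proposition 6.1.** *Let $\gamma=a\mu+b\lambda$ and $\gamma'=a'\mu+b'\lambda$, where $a,a'>0$ and $ab'-a'b=1$. Then*
$$\big(\bar d(\gamma')+s(b',a')\big)-\big(\bar d(\gamma)+s(b,a)\big)\ \ge\ \frac{1-k^{-2}}{12aa'} .$$

*Proof.* Write $W=W(\gamma,\gamma')$, $Y=M(\gamma)$ and $Y'=M(\gamma')$. Put $P=ak$ and $P'=a'k$. These are the orders of the two cores. In particular, both ends include into $W$ by isomorphisms on $H_1(\,\cdot\,;\mathbb Q)$, so (F2) applies.

*Step 1: cohomology.* Let $u,u'\in H^2(W)$ be the images of generators of $H^2(W,Y)\cong\mathbb Z$ and $H^2(W,Y')\cong\mathbb Z$. The restrictions from $H^2(W)$ to $H^2(Y)$ and $H^2(Y')$ are onto, with kernels $\langle u\rangle$ and $\langle u'\rangle$.

The image of $H_2(W)\to H_2(W,Y)\cong\mathbb Z$ is $P\mathbb Z$, because the attaching circle has order $P$. So, modulo torsion, $u$ is $P$ times a primitive class. Likewise $u'$ is $P'$ times a primitive class.

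The restriction of $u'$ to $Y$ is Poincaré dual to $\pm[K_\gamma]$, which is torsion. Hence $u$ and $u'$ are rationally proportional. It follows that a class in $H^2(W)$ is torsion on $Y$ if and only if it is torsion on $Y'$. These classes form a subgroup $A$ of rank one. A surjection $\xi\colon A\to\mathbb Z$ has finite kernel and satisfies
$$|\xi(u)|=P,\qquad|\xi(u')|=P'.$$

The core and cocore of the handle meet once, so $u\cdot u'=\pm1$. Since $W$ is negative semidefinite, it follows that
$$x^2=-\frac{\xi(x)^2}{PP'}\qquad\text{for all }x\in A.$$

*Step 2: spin$^c$ structures.* Let $S$ be the set of spin$^c$ structures on $W$ that are torsion on the ends. It is an $A$-torsor. Restriction identifies $S/\langle u\rangle$ and $S/\langle u'\rangle$ with the sets of torsion spin$^c$ structures on $Y$ and $Y'$.

Put $y(\mathfrak s)=\frac12\xi(c_1(\mathfrak s))$, so that $y(\mathfrak s+x)=y(\mathfrak s)+\xi(x)$. The image of $y$ is either $\mathbb Z$ or $\frac12+\mathbb Z$, and each fibre has $N=|\ker\xi|$ elements. By (F2),
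$$d(Y',\mathfrak s|_{Y'})-d(Y,\mathfrak s|_Y)\ge\frac14-\frac{y(\mathfrak s)^2}{PP'}\qquad(\mathfrak s\in S).\tag{6.1}$$

*Step 3: averaging.* Choose independent random variables $U,U',E$ as follows.

* $U$ is uniform on the $P$ numbers $-\frac{P-1}2,\,-\frac{P-3}2,\,\dots,\,\frac{P-1}2$.
* $U'$ is defined in the same way with $P'$ in place of $P$.
* If $U+U'$ takes values in the image of $y$, then $E=0$. Otherwise $E=\pm\frac12$ with equal probabilities.

Choose $\mathfrak s$ uniformly from the fibre $y^{-1}(U+U'+E)$.

The summand $U$ makes $y(\mathfrak s)$ uniformly distributed modulo $P$. So each $\langle u\rangle$-orbit in $S$ has probability $1/(NP)$. This means that $\mathfrak s|_Y$ is uniformly distributed among the torsion spin$^c$ structures on $Y$. The summand $U'$ gives the same conclusion for $\mathfrak s|_{Y'}$.

The three variables have mean zero, so
$$\mathbb E\,[y(\mathfrak s)^2]\le\frac{P^2-1}{12}+\frac{P'^2-1}{12}+\frac14=\frac{P^2+P'^2+1}{12}.$$
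Taking expectations in (6.1) gives
$$\bar d(\gamma')-\bar d(\gamma)\ge\frac14-\frac{a^2+a'^2+k^{-2}}{12aa'}.\tag{6.2}$$

*Step 4: reciprocity.* From $ab'-a'b=1$ we get $s(b',a')=s(a,a')$ and $s(b,a)=-s(a',a)$. By (2.2),
$$s(b',a')-s(b,a)=-\frac14+\frac{a^2+a'^2+1}{12aa'}.$$
Adding this to (6.2) proves the proposition. ∎

*Proof of Theorem C.* Write the cosmetic pair as in (3.1). Sum Proposition 6.1 along the path (3.3), using $1/(a_ia_{i+1})=b_{i+1}/a_{i+1}-b_i/a_i$. This gives
$$\big(\bar d(\beta)-\bar d(\alpha)\big)+\big(s(q',p)-s(q,p)\big)\ \ge\ \frac{(1-k^{-2})(q'-q)}{12p}.$$
The first bracket vanishes because $M(\alpha)\cong M(\beta)$. The second vanishes by Proposition 5.4. Since $q'>q$, we conclude that $k=1$.

Thus $K_\mu\subset M(\mu)$ is null-homologous, with Seifert longitude $\lambda$. The two slopes have surgery coefficients $p/q$ and $p/q'$, up to a common sign. This proves parts 1 and 2.

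If $b_1(M)=1$, then $M(\mu)$ is a rational homology sphere. The two fillings have the same Casson–Walker invariant and the same Dedekind sum. So (F3) gives $\frac{q'-q}p\,\Delta_M''(1)=0$, which proves part 3.

Finally, if a knot is not determined by its complement, its meridian belongs to a cosmetic pair. Its homology class then has order $pk=p$ by Lemma 3.1. Its self-linking number has order $p$ by (3.2). ∎

## 7. L-spaces

*Proof of Theorem A.* Since $M$ has an L-space filling, $b_1(M)=1$. By Theorem C, it suffices to show that $\Delta_M''(1)>0$.

In the notation of (F4), put
$$w_i=\frac1{|T|}\sum_{\phi(h)=i}a_h\quad(i\ge0),\qquad w_{-1}=0.$$
Then $0\le w_i\le1$ and $w_0>0$. Let $D$ be the degree of the polynomial $(1-t)\sum_i w_it^i$. By (F4), $D\ge1$ and $w_i=1$ for $i\ge D$. The normalized Alexander polynomial is
$$\Delta_M(t)=\sum_{i=0}^D(w_i-w_{i-1})\,t^{\,i-D/2}.$$

By symmetry, $\Delta_M'(1)=0$. Put $g(i)=(i-D/2)^2$ and $r=\lfloor D/2\rfloor$. Summation by parts gives
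$$
\begin{aligned}
\Delta_M''(1)&=\sum_{i=0}^D(w_i-w_{i-1})\,g(i)\\
&=g(r)+\sum_{0\le i<r}w_i\big(g(i)-g(i+1)\big)+\sum_{r\le i<D}(1-w_i)\big(g(i+1)-g(i)\big).
\end{aligned}
$$
Every term in the last line is nonnegative. If $D$ is odd, then $g(r)=\frac14$. If $D$ is even, then $r\ge1$ and the term $w_0(g(0)-g(1))$ is positive. Hence $\Delta_M''(1)>0$, and $M$ has no cosmetic pair.

If a nontrivial surgery on a knot in an L-space $Y$ gives $Y$, then the meridian and the surgery slope are two L-space slopes that form a cosmetic pair. So the exterior has compressible boundary. ∎

*Proof of Corollary 1.2.* Let $M$ be the branched double cover of the tangle. The branched double covers of the links $\tau(r)$ are the fillings of $M$, and distinct values of $r$ give distinct slopes [Wat, Proposition 3.7]. Isotopic links have the same oriented branched double cover. The branched double cover of a thin link is an L-space [Wat, Proposition 4.2]. Both statements now follow from Theorem A. ∎
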